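# The isoperimetric inequality for Riesz capacities of every order, and the capacity ratio conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that balls minimize Riesz capacity among compact sets of given volume in $\mathbb R^n$, for every kernel $|x-y|^{-p}$ with $0<p<n$ and for the logarithmic kernel. This was known for $p\ge n-2$, where the maximum principle holds. More generally, balls maximize $\operatorname{Cap}_q/\operatorname{Cap}_p$ whenever $p<q<n$ and $q\ge n-2$, and equality is rigid. This proves the Clark–Laugesen ball conjecture in that range, and completely in dimensions one and two.

## 1. Introduction

For real $p<n$ put
$$k_p(r)=\frac{r^{-p}-1}{p}\quad(p\neq0),\qquad k_0(r)=-\log r .$$
For a nonempty compact set $K\subset\mathbb R^n$ define
$$W_p(K)=\min_\mu\iint k_p(|x-y|)\,d\mu(x)\,d\mu(y),\qquad k_p(\operatorname{Cap}_pK)=W_p(K),$$
where $\mu$ ranges over probability measures on $K$. A minimizer is a *$p$-equilibrium measure*. For $p>0$, the number $(\operatorname{Cap}_pK)^p$ is the usual Riesz capacity of order $\alpha=n-p$. With $B$ the closed unit ball, set
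$$r_p(K)=\frac{\operatorname{Cap}_pK}{\operatorname{Cap}_pB},\qquad r_n(K)=\Big(\frac{|K|}{|B|}\Big)^{1/n}.$$

The existence theory for minimal energy problems does not need a maximum principle. For instance, Zorii's theorem [Z] covers condensers with infinitely many plates and Riesz kernels of all orders, with hypotheses stated in terms of the capacities of the plates. But for orders $\alpha>2$ the most basic sharp estimate of these capacities, the isoperimetric inequality $r_p\ge r_n$, has been missing.

### Previous results

* The inequality $r_{n-2}\ge r_n$ is the classical Poincaré–Carleman–Szegő theorem. Watanabe [W] proved $r_p\ge r_n$ for $n-2<p<n$; see also Betsakos [Be] and Méndez-Hernández [MH]. The question for general orders goes back at least to Mattila [Ma]. These proofs use the symmetric $\alpha$-stable process, which does not exist for $\alpha>2$. To my knowledge the cases $0\le p<n-2$ were open, including logarithmic capacity in $\mathbb R^3$.
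* Pólya and Szegő [PS] conjectured in 1945 that $r_1\le r_0$ in the plane. Clark and Laugesen [CL1] conjectured that $r_q\le r_p$ for all $0\le p<q<n$, and also for $p<0$ when $q>p$ and $q\ge n-2$. Results for negative exponents appear in [CL1] and [Fa].
* Deng [D] recently proved the Pólya–Szegő conjecture, and more generally $r_q\le r_{n-2}$ for $n\ge2$ and $n-2<q<n$. In his theorem the smaller exponent is fixed at $n-2$.

### New results

**Theorem 1.** *Let $n\ge1$ and let $K\subset\mathbb R^n$ be nonempty and compact. If $p<q\le n$ and $q\ge n-2$, then*
$$r_q(K)\le r_p(K).$$
*Suppose also that $p>-2$, or $p>-1$ if $n=1$. If $r_q(K)=r_p(K)>0$, then $K$ has the same $p$-equilibrium measure as some ball.*

The two main new cases are $-2<p<q=n-2$ and $n-2<p<q<n$. The part of the Clark–Laugesen ball conjecture that we do not settle is $0\le p<q<n-2$, which is empty for $n\le2$.

**Corollary 2 (isoperimetric inequality).** *Let $0\le p<n$, let $K\subset\mathbb R^n$ be compact with $|K|>0$, and let $K^*$ be a closed ball of the same volume. Then*
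$$\operatorname{Cap}_pK\ge\operatorname{Cap}_pK^*.$$
*Equality holds if and only if $K$ is the union of a closed ball and a set of inner $p$-capacity zero.*

Section 5 gives a consequence for the condensers of [Z].

For $p<n-2$ we prove a stronger statement: one trial measure works for all radial superharmonic kernels at once. Let $G(x)=|x|^{2-n}$ and $J=(0,\infty)$ if $n\ge3$. Let $G(x)=-\log|x|$ and $J=\mathbb R$ if $n=2$. Write $\sigma_R$ for the uniform probability measure on a sphere of radius $R$.

**Theorem 3.** *Let $n\ge2$, let $R=\operatorname{Cap}_{n-2}K>0$, and let $\mu$ be the $(n-2)$-equilibrium measure of $K$. For every smooth, nondecreasing, concave $\psi:J\to\mathbb R$,*
$$\iint\psi(G(x-y))\,d\mu\,d\mu\le\iint\psi(G(x-y))\,d\sigma_R\,d\sigma_R .$$
*If $\psi''<0$ everywhere, equality holds only when $\mu$ is uniform on a sphere of radius $R$.*

**Methods.** Theorem 3 comes from a concavity formula for two-point energies along the level sets of the Newtonian potential. Monotonicity formulas for local integrals over these level sets are well known; see [AM].

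For $p\ge n-2$ we use the extension to a half-space [CS] and the same scheme as Deng [D], in which a gradient estimate produces a comparison function. Deng proves his estimate for $p=n-2$ by Hölder's inequality. We prove a sharp estimate for all $p\ge n-2$ by a Bochner identity and the maximum principle, in the spirit of Modica [Mo].

## 2. Standard facts

We use the following results; see [L], [BHS] and [CL2, Appendix A]. Write $U_p^\mu(x)=\int k_p(|x-y|)\,d\mu(y)$.

**(F1)** Let $-2<p<n$ and $W_p(K)<\infty$. The equilibrium measure $\mu$ is unique and is determined by its potential. The set $\{x\in K:U^\mu_p(x)<W_p(K)\}$ is a countable union of compact sets of $p$-capacity zero, and is empty if $p<0$. Also, $\operatorname{Cap}_pK$ is nonincreasing in $p$.

**(F2)** If moreover $p\ge n-2$, then $U_p^\mu\le W_p(K)$ on $\mathbb R^n$. This is Frostman's maximum principle. For $n=1$ and $p<0$ it follows because the potential is continuous, convex on the gaps of the support, and monotone outside its convex hull.

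**(F3)** For $-2<p\le n-2$ the equilibrium measure of $B$ is $\sigma_1$. For $n-2\le p<n$ the equilibrium potential of $B$ is constant on $B$, and
$$W_p(B)=\frac1p\left(\frac{\Gamma(1+\frac p2)\,\Gamma(\frac{n-p}2)}{\Gamma(\frac n2)}-1\right),$$
interpreted by continuity at $p=0$.

**(F4)** (Evans' theorem.) If $q>0$, a nonempty compact set $E$ of $q$-capacity zero carries a probability measure whose $q$-potential is $+\infty$ on $E$.

**(F5)** Let $n\ge 2$ and $p=n-2$. Filling in the bounded components of $\mathbb R^n\setminus K$ does not change the equilibrium measure. If $K$ is a finite union of closed cubes, the equilibrium potential equals $W_p(K)$ everywhere on the filled-in set. If $K_j\downarrow K$ and $\operatorname{Cap}_pK>0$, the capacities converge and the equilibrium measures converge weakly.

**(F6)** One has $r_q(K)\to r_n(K)$ as $q\uparrow n$. If $n=1$ and $p\le-1$, then $r_p(K)=\frac12\operatorname{diam}K$. Both statements are in [CL2, Theorem 1.1]. If $n\ge2$ and $p\le-2$, then $r_p(K)\ge r_{n-2}(K)$, as a consequence of Szegő's isodiametric theorem [CL1, Theorem 13].

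## 3. Proof of Theorem 3

We also write $G(r)$ for the value of $G$ at $|x|=r$. Let $\gamma>0$ satisfy $-\Delta G=\gamma\delta_0$. By scaling, assume $R=1$. Put $s_1=G(1)$ and $u=G*\mu$, so that $u\le s_1$.

For $s\in J$ with $s\le s_1$, define
$$\mu_s=-\gamma^{-1}\Delta\min(u,s).$$
The function $\min(u,s)$ is superharmonic and equals $u$ near infinity. Hence $\mu_s$ is a probability measure with potential $\min(u,s)$. If $G(R_s)=s$, then $\mu_s$ is supported within distance $R_s$ of $K$. It depends weakly continuously on $s$, and $\mu_{s_1}=\mu$.

Let $\Omega$ be the unbounded component of $\mathbb R^n\setminus K$. Call $s$ *good* if the closed set $\{u\le s\}$ lies in $\Omega$. Every $s<G(\operatorname{diam}K)$ is good. By (F5), every $s<s_1$ is good when $K$ is a finite union of cubes. For good $s$, the measure $\mu-\mu_s$ is the charge distribution of the condenser with plates $K$ and $\{u\le s\}$.

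By Sard's theorem, almost every good $s$ is a regular value of $u$. For such $s$, the set $\Sigma_s=\{u=s\}$ is the smooth boundary of the bounded open set $D_s=\{u>s\}$. With $Z=\nabla u/|\nabla u|^2$ we have
$$d\mu_s=\gamma^{-1}|\nabla u|\,dA\ \text{ on }\Sigma_s,\qquad Z\,d\mu_s=\gamma^{-1}\nabla\mathbf 1_{D_s}.\tag{1}$$

### 3.1. The second derivative of a two-point energy

**Lemma 4.** *Let $k$ be smooth on $\mathbb R^n\times J$, and put $E(s)=\iint k(x-y,s)\,d\mu_s(x)\,d\mu_s(y)$. On any open interval of good levels, $E\in W^{2,1}_{\rm loc}$, and almost everywhere*
$$E''(s)=\iint\Big[\partial_s^2k+2\,\nabla\partial_sk\cdot Y+(\Delta k)\,|Y|^2\Big]\,d\mu_s\,d\mu_s,\qquad Y=Z(x)-Z(y).\tag{2}$$
*The derivatives of $k$ are evaluated at $(x-y,s)$.*

*Proof.* For $\varphi\in C_c^\infty(\mathbb R^n)$ let
$$m(s)=\int\varphi\,d\mu_s=-\gamma^{-1}\int\min(u,s)\,\Delta\varphi\,dx .$$
Then $m'(s)=-\gamma^{-1}\int_{D_s}\Delta\varphi\,dx$. The critical set of the nonconstant harmonic function $u|_\Omega$ has measure zero. So the coarea formula shows that $m'$ is locally absolutely continuous. By (1), for almost every $s$,
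$$m'(s)=\int\nabla\varphi\cdot Z\,d\mu_s,\qquad m''(s)=\int\Delta\varphi\,|Z|^2\,d\mu_s.\tag{3}$$
A cutoff extends (3) to all smooth $\varphi$. The coarea formula also shows that $s\mapsto\int|Z|^2d\mu_s$ is locally integrable.

Let $P(x,y,s)$ be a polynomial. By (3) and the product rule, the second derivative of $\iint P\,d\mu_s\,d\mu_s$ is the integral against $\mu_s\otimes\mu_s$ of
$$\begin{aligned}&\partial_s^2P+2\nabla_x\partial_sP\cdot Z(x)+2\nabla_y\partial_sP\cdot Z(y)\\&\quad+\Delta_xP\,|Z(x)|^2+\Delta_yP\,|Z(y)|^2+2\sum_{i,j}\partial_{x_i}\partial_{y_j}P\;Z_i(x)Z_j(y).\end{aligned}$$
For $s$ in a compact interval, this integral is bounded by $C\|P\|_{C^2}\big(1+\int|Z|^2d\mu_s\big)$, where the norm is taken on a fixed box. By $C^2$ approximation, the formula and the $W^{2,1}_{\rm loc}$ regularity hold for every smooth $P$.

Take $P=k(x-y,s)$. The last term becomes $-2\sum\partial_i\partial_jk\;Z_i(x)Z_j(y)$. Use the second identity in (1) to integrate by parts in $x$ and in $y$:
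$$\iint\sum_{i,j}\partial_i\partial_jk\;Z_i(x)Z_j(y)\,d\mu_s\,d\mu_s=-\gamma^{-2}\int_{D_s}\!\int_{D_s}\Delta^2k\,dx\,dy=\iint\Delta k\;Z(x)\cdot Z(y)\,d\mu_s\,d\mu_s .$$
The last three terms therefore integrate to $\iint\Delta k\,|Y|^2\,d\mu_s\,d\mu_s$. ∎

### 3.2. Concavity

For $t,s\in J$ define
$$F(t,s)=s\,\psi(t/s),\quad \tau=t/s\quad(n\ge3);\qquad\quad F(t,s)=\psi(t-s),\quad\tau=1\quad(n=2).$$
In both cases
$$F_t\ge0,\qquad F_{tt}\le0,\qquad F_{ts}=-\tau F_{tt},\qquad F_{ss}=\tau^2F_{tt}.$$
The functions $G_\varepsilon(x)=G(\sqrt{|x|^2+\varepsilon^2})$ are smooth and superharmonic, and they increase to $G$ as $\varepsilon\downarrow0$. Put
$$E_\varepsilon(s)=\iint F(G_\varepsilon(x-y),s)\,d\mu_s\,d\mu_s\qquad(\varepsilon\ge0).$$
For $\varepsilon>0$ and almost every good $s$, Lemma 4 gives
$$E_\varepsilon''=\iint\Big[F_{tt}\,Q_\varepsilon+F_t\,\Delta G_\varepsilon\,|Y|^2\Big]\,d\mu_s\,d\mu_s,\tag{4}$$
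where
$$Q_\varepsilon=\tau^2-2\tau\,\nabla G_\varepsilon\cdot Y+|\nabla G_\varepsilon|^2|Y|^2\ge0 .$$
Thus $E_\varepsilon$ is concave on the good levels.

For general $K$, take finite unions of cubes $K_j\downarrow K$, with equilibrium potentials $u_j$. Formula (4) does not depend on the normalization of capacity. By (F5), every $s<s_1$ is good for $K_j$ when $j$ is large, and $u_j\to u$ in $L^1_{\rm loc}$. Hence the measures $-\gamma^{-1}\Delta\min(u_j,s)$, whose supports are uniformly bounded, converge weakly to $\mu_s$.

It follows that $E_\varepsilon$ is concave for $s<s_1$, and by continuity for $s\le s_1$. By monotone convergence, $E_0$ is concave too. It is finite because $\psi$ has an affine majorant and $\iint G\,d\mu_s\,d\mu_s\le s$.

### 3.3. Comparison with the sphere

Let $\tilde\mu_s$ be the image of $\mu_s$ under $x\mapsto x/R_s$, and put
$$A(s)=\iint\psi(G(x-y))\,d\tilde\mu_s\,d\tilde\mu_s .$$
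The measures $\tilde\mu_s$ are supported in a fixed ball, so $A$ is bounded below.

If $n\ge3$, then $E_0(s)=sA(s)$ is concave on $(0,1]$ and $E_0(0+)\ge0$. If $n=2$, then $A=E_0$ is concave and bounded below on $(-\infty,0]$. In both cases *$A$ is nonincreasing*.

Now let $s\downarrow\inf J$, so that $R_s\to\infty$. The image of $\mu$ under $x\mapsto x/R_s$ tends to $\delta_0$. Hence the potential of $\tilde\mu_s$ tends in $L^1_{\rm loc}$ to $\min(G,s_1)=G*\sigma_1$, and $\tilde\mu_s\to\sigma_1$ weakly. Moreover,
$$\iint G\,d\tilde\mu_s\,d\tilde\mu_s\le s_1=\iint G\,d\sigma_1\,d\sigma_1 .$$
For large $C>0$, the kernel $CG-\psi(G)$, given the value $+\infty$ at the origin, is lower semicontinuous and locally bounded below. Its energy is therefore weakly lower semicontinuous on measures in a fixed ball. Writing $\psi(G)=CG-(CG-\psi(G))$, we obtain
$$A(s_1)\le\lim_{s\downarrow\inf J}A(s)\le\iint\psi(G)\,d\sigma_1\,d\sigma_1 .\tag{5}$$
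This is the asserted inequality.

### 3.4. Equality

Suppose that $\psi''<0$ and that equality holds. By (5), $A$ is constant, so $E_0$ is affine. Thus $E_\varepsilon''\to0$ in distributions.

Test (4) against a nonnegative function supported in the good levels and apply Fatou's lemma. For almost every good $s$, we get $Q_0=0$ almost everywhere for $\mu_s\otimes\mu_s$. Fix such an $s$ that is a regular value. Since
$$Q_0=\Big|\,|\nabla G|\,Y-\tau\frac{\nabla G}{|\nabla G|}\Big|^2,$$
continuity gives
$$Z(x)-Z(y)=-c\,(x-y)\qquad(x,y\in\Sigma_s).$$
Here $c=1/((n-2)s)$ for $n\ge3$, and $c=1$ for $n=2$.

So $Z(x)=-c(x-x_0)$ on $\Sigma_s$ for some $x_0$. As $Z$ is normal to $\Sigma_s$, each component of $\Sigma_s$ is a sphere centered at $x_0$. The outermost one encloses $K$. Outside it, $u-G(\cdot-x_0)$ is harmonic, has constant boundary values, and is $O(|x|^{1-n})$. It therefore vanishes there, and by analytic continuation $u=G(\cdot-x_0)$ in $\Omega$.

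Since $u\le G(1)$, the closed unit ball about $x_0$ lies in $\mathbb R^n\setminus\Omega$. The uniform measure on its boundary has the same Newtonian energy as $\mu$. By (F5) and uniqueness, it equals $\mu$. ∎

## 4. The range $n-2\le p<q<n$

In this section $n\ge1$, $n-2\le p<n$ and $p>-1$. Put $\alpha=n-p$. Write $X=(x,z)\in\mathbb R^{n+1}$ and identify $\mathbb R^n$ with $\{z=0\}$. The operator
$$L_p=\Delta+\frac{1-\alpha}{z}\,\partial_z$$
annihilates $k_p(|X-y|)$ for $y\in\mathbb R^n$ and $X\neq y$. For smooth functions that are even in $z$, we interpret $z^{-1}\partial_z$ as $\partial_z^2$ on $\{z=0\}$.

Define
$$f_p(b)=\int_0^bt^{\alpha-1}(1+t^2)^{-n/2}\,dt .$$
Then
$$f_p(b)=W_p(B)-k_p(b)+O(b^{-p-2})\qquad(b\to\infty).\tag{6}$$
Indeed, $f_p'+k_p'=O(b^{-p-3})$, so $f_p+k_p$ has a limit at infinity, and this limit is analytic in $p\in(-2,n)$. For $p>0$ a beta integral identifies it with the expression in (F3). The remaining cases follow by analyticity.

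Define $\Phi>0$ on $(0,f_p(\infty))$ by $\Phi(f_p(b))=bf_p'(b)$. With $\theta=b^2/(1+b^2)$, differentiation gives
$$\Phi'=\alpha-n\theta,\qquad\Phi\Phi''=-2n\theta(1-\theta)<0.\tag{7}$$

### 4.1. A Bochner identity

Let $v$ be a smooth solution of $L_pv=0$ in $\{z>0\}$ such that $0<v<f_p(\infty)$ and $w:=v_z/z>0$. Put $b=f_p^{-1}(v)$. For a constant $\delta\ge0$, set
$$\Psi=\Phi(v)+\delta,\qquad S=|\nabla v|^2-w\Psi .$$
Let $e$ be the unit vector in the $z$ direction, and write
$$g=\nabla v,\qquad M=I-\frac{D^2v}{w},\qquad \eta=\frac{\Psi e}{z},\qquad\xi=2g-\eta,\qquad c=2-\Phi'(v).$$
Matrix norms below are Hilbert–Schmidt norms.

**Lemma 5.** *At a point where $S=0$ and $\nabla S=0$, we have $\xi\ne0$ and*
$$\frac{L_pS}{w^2}=2\,\Big|M-c\,\frac{g\otimes g}{|g|^2}-(1-\theta)\Pi\Big|^2-\delta\,\Phi''(v),\tag{8}$$
*where $\Pi$ is the orthogonal projection of $\mathbb R^{n+1}$ onto $\xi^\perp$.*

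*Proof.* The equation reads $\Delta v=(\alpha-1)w$, so $\operatorname{tr}M=p+2$. Differentiating $v_z=zw$ and the equation gives
$$\nabla w=-\frac wz\,Me,\qquad L_pw=-\frac{2w_z}{z}=\frac{2w}{z^2}\,e\cdot Me,$$
$$L_p|g|^2=2|D^2v|^2+2(1-\alpha)w^2=2w^2\big(|M|^2-p-2\big).$$
Also $\nabla|g|^2=2w(g-Mg)$, and hence $\nabla S=w\,(cg-M\xi)$.

At the given point, therefore,
$$M\xi=cg,\qquad g\cdot\eta=w\Psi=|g|^2,\qquad g\cdot\xi=|g|^2>0 .$$
Put $t=g\cdot Mg/|g|^2$. From $M\eta=2Mg-cg$ we get
$$g\cdot M\eta=(2t-c)|g|^2,\qquad\eta\cdot M\eta=(4t-3c)|g|^2 .$$
The product rule gives
$$L_pS=L_p|g|^2-\Psi L_pw-2\Phi'\,\nabla w\cdot g-w\Phi''|g|^2.$$
Using $|g|^2=w\Psi$, we obtain
$$\begin{aligned}\frac{L_pS}{w^2}&=2\big(|M|^2-p-2\big)-2\,\frac{\eta\cdot M\eta}{|g|^2}+2(2-c)\,\frac{g\cdot M\eta}{|g|^2}-\Psi\Phi''\\&=2\big(|M|^2-2ct+c^2\big)-2(p+2-c)-\Psi\Phi''.\end{aligned}$$

Let $M_0=M-c\,g\otimes g/|g|^2$. This symmetric matrix satisfies
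$$|M_0|^2=|M|^2-2ct+c^2,\qquad M_0\xi=0,\qquad\operatorname{tr}M_0=p+2-c=n(1-\theta).$$
By (7),
$$\frac{L_pS}{w^2}=2|M_0|^2-2n(1-\theta)^2-\delta\Phi''.$$
Finally, $M_0\Pi=M_0$ and $\Pi$ has rank $n$. Hence $|M_0-(1-\theta)\Pi|^2=|M_0|^2-n(1-\theta)^2$, which proves (8). ∎

### 4.2. The gradient estimate

**Proposition 6.** *Let $\mu$ be a compactly supported probability measure with $U_p^\mu\le W_p(B)$ on $\mathbb R^n$. Put*
$$v(X)=W_p(B)-\int k_p(|X-y|)\,d\mu(y),\qquad b=f_p^{-1}(v).$$
*Then for $z>0$,*
$$|\nabla v|^2\le\frac{v_z}{z}\,\Phi(v),\qquad\text{or equivalently}\qquad|\nabla b|^2\le\frac{b\,b_z}{z}.\tag{9}$$

*Proof.* Convolution with a Gaussian preserves the bound on the potential. As its width tends to zero, the resulting functions $v$ and $\nabla v$ converge pointwise in $\{z>0\}$. So it suffices to prove (9) for the convolved measure, which has a positive Schwartz density $\rho$.

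For $z>0$ we have $0<v<f_p(\infty)$ and
$$\nabla v=\int\frac{X-y}{|X-y|^{p+2}}\,\rho(y)\,dy,\qquad w=\int\frac{\rho(y)\,dy}{|X-y|^{p+2}}>0 .$$
Let $P=|\nabla v|^2/w-\Phi(v)$. We claim that $\limsup P\le0$ at the boundary of the half-space and at infinity.

*As $X\to(x_0,0)$.* Fatou's lemma gives $w\to\infty$, because $p+2\ge n$ and $\rho>0$. The horizontal gradient $\nabla_xv=-\int k_p(|X-y|)\nabla\rho(y)\,dy$ stays bounded. By dominated convergence,
$$\frac{v_z^2}{w}=z^2w=\int\frac{z^2}{(|y|^2+z^2)^{p/2+1}}\,\rho(x-y)\,dy\to0 .$$
So $|\nabla v|^2/w\to0$, and $\limsup P\le0$.

*As $|X|\to\infty$.* Here $v\to f_p(\infty)$, so $b\to\infty$. The Cauchy–Schwarz inequality and (6) give
$$\frac{|\nabla v|^2}{w}\le\int|X-y|^{-p}\rho(y)\,dy=1+p\,(W_p(B)-v)=b^{-p}+O(b^{-p-2}).$$
Also $\Phi(v)=b^{-p}+O(b^{-p-2})$. This proves the claim.

If $P$ were positive somewhere, it would therefore attain a maximum $\delta>0$ in $\{z>0\}$. Then $S=w(P-\delta)$ has an interior maximum equal to $0$. At that point $\nabla S=0$ and $L_pS\le0$. But (7) and (8) give $L_pS\ge-\delta w^2\Phi''>0$, a contradiction. ∎

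### 4.3. Comparison of capacities

**Proposition 7.** *If $p<q<n$, then $r_q(K)\le r_p(K)$. If $r_q(K)=r_p(K)>0$, then $K$ has the same $p$-equilibrium measure as a ball.*

*Proof.* We may assume $r_q(K)>0$. Then $r_p(K)>0$, and we scale so that $r_p(K)=1$. By (F2), Proposition 6 applies to the $p$-equilibrium measure of $K$. Let $v$ and $b$ be the resulting functions on $\mathbb R^{n+1}$. Let $\mu'$ be the $q$-equilibrium measure, and put
$$h=f_q(b),\qquad v_q(X)=W_q(K)-\int k_q(|X-y|)\,d\mu'(y).$$
Both functions are nonnegative, even in $z$, and continuous off $K$. Also $L_qv_q=0$ off $K$.

**Step 1: $h$ is a subsolution.** We have
$$L_q=L_p+\frac{q-p}{z}\,\partial_z,\qquad\frac{f_q''}{f_q'}=\frac{f_p''}{f_p'}-\frac{q-p}{b},\qquad L_pb=-\frac{f_p''}{f_p'}\,|\nabla b|^2 .$$
On $\{h>0\}\setminus K$ the function $h$ is smooth, and (9) gives
$$L_qh=(q-p)\,f_q'(b)\Big(\frac{b_z}{z}-\frac{|\nabla b|^2}{b}\Big)\ge0.\tag{10}$$
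At points with $z=0$ this holds by continuity.

At infinity, $v=W_p(B)-k_p(|X|)+O(|X|^{-p-1})$. Thus (6) gives $b=|X|+O(1)$, and
$$\begin{aligned}h&=W_q(B)-k_q(|X|)+O(|X|^{-q-1}),\\ v_q&=W_q(K)-k_q(|X|)+O(|X|^{-q-1}).\end{aligned}\tag{11}$$

**Step 2: a comparison principle.** *If $\lambda>0$ and $\limsup_{|X|\to\infty}(h-\lambda v_q)\le0$, then $h\le\lambda v_q$ off $K$.*

The function $h$ is finite and upper semicontinuous. It vanishes on $K\setminus E$, where $E$ is the exceptional set in (F1) for the exponent $p$.

If $E$ is empty, put $N=0$. Otherwise $q>p\ge0$. Summing measures given by (F4), we get a finite measure $\nu$ on $K$ such that $N(X)=\int|X-y|^{-q}d\nu(y)$ is infinite on $E$. This function is lower semicontinuous, and $L_qN=0$ off $K$.

For $\varepsilon>0$, consider $\varphi=h-\lambda v_q-\varepsilon N$ on $\mathbb R^{n+1}\setminus K$. Its upper limit is at most $0$ at every point of $K$ and at infinity. Suppose that $O=\{\varphi>a\}$ is nonempty for some $a>0$. Then $\overline O$ is a compact subset of $\{h>0\}\setminus K$.

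For small $\varepsilon'>0$, the function $\varphi+\varepsilon'|x|^2$ has a local maximum in $O$. At that point $L_q(\varphi+\varepsilon'|x|^2)\le0$. This remains true if $z=0$, since there $L_q=\Delta_x+(q+2-n)\partial_z^2$ and $q+2-n>0$. But (10) gives $L_q(\varphi+\varepsilon'|x|^2)\ge2n\varepsilon'$. Hence $\varphi\le0$, and we let $\varepsilon\to0$.

**Step 3: the inequality.** If $q>0$, take $\lambda=r_q(K)^q$. By (11),
$$\lambda v_q-h=\frac{1-\lambda}{q}\,|X|^{-q}+O(|X|^{-q-1}).$$
Step 2 shows that this is nonnegative, so $\lambda\le1$.

If $q\le0$, which occurs only for $n=1$, then (11) shows that Step 2 applies to every $\lambda>1$. Thus $h\le v_q$. Since $q>-1$, letting $|X|\to\infty$ gives $W_q(B)\le W_q(K)$.

In both cases $r_q(K)\le1$.

**Step 4: equality of radii forces equality in (9).** Suppose that $r_q(K)=1$. Near infinity, $d=v_q-h$ satisfies
$$d\ge0,\qquad L_qd\le0,\qquad d=O(|X|^{-q-1}).$$
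Put $\beta=q+1-n>-1$, and let $\bar d(r)$ be the mean of $d$ over $|X|=r$ with weight $|z|^\beta$. We have $|z|^\beta L_qd=\operatorname{div}(|z|^\beta\nabla d)$, and $|z|^\beta d_z\to0$ as $z\to0$. By the divergence theorem, $r^{q+1}\bar d'(r)$ is nonincreasing for large $r$.

So $\bar d$ is a nonnegative concave function of $t=-k_q(r)$. If $q>0$, it is $o(1/q-t)$ as $t\uparrow1/q$. If $q\le0$, it tends to $0$ as $t\to\infty$. Either condition forces $\bar d=0$.

Hence $d=0$ near infinity, and (10) gives equality in (9) there. By real analyticity, equality holds throughout $\{z>0\}$.

**Step 5: rigidity.** Now $S\equiv0$ in Lemma 5, with $\delta=0$. So (8) gives
$$D^2v=w\Big(I-c\,\frac{g\otimes g}{|g|^2}-(1-\theta)\Pi\Big).\tag{12}$$
The right side is a fixed smooth function of $(z,v,\nabla v)$ on the open set where $z>0$, $0<v<f_p(\infty)$, $v_z>0$ and $\xi\ne0$. By uniqueness for ordinary differential equations along segments, a solution of (12) is determined by its value and gradient at one point.

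Let $v_B$ be the function $v$ for the set $B$. Step 4 applies to $B$ as well. The equations $L_pv=0$ and $S=0$ are invariant under dilations and horizontal translations. Hence every function
$$\tilde v(x,z)=v_B\big((x-x_0)/R,\;z/R\big)$$
solves (12).

Choose $x_0$ to minimize $v(\cdot,1)$. By (F3), $v_B(0,z)$ increases from $0$ to $f_p(\infty)$, so we can choose $R$ with $\tilde v(x_0,1)=v(x_0,1)$. At $(x_0,1)$ both horizontal gradients vanish, and $S=0$ forces both vertical derivatives to equal $\Phi(v)$. Therefore $v=\tilde v$.

The expansion $b=|X|+O(1)$ gives $R=1$. Letting $z\downarrow0$ shows that $K$ and $x_0+B$ have the same equilibrium potential, and hence the same equilibrium measure. ∎

## 5. Proofs of the main results

**Proof of Theorem 1.** If $p\ge n-2$ and $p>-1$, the theorem is Proposition 7 when $q<n$. For $q=n$ the inequality follows from (F6). Equality then forces $r_p=r_{q'}$ for $p<q'<n$, so Proposition 7 again gives rigidity.

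If $n=1$ and $p\le-1$, then $r_p(K)=\frac12\operatorname{diam}K\ge r_q(K)$, because $K$ lies in an interval of length $\operatorname{diam}K$.

It remains to treat $n\ge2$ and $p<n-2$. We already know that $r_q\le r_{n-2}$. So we may assume $R=r_{n-2}(K)>0$, and we must show that $R\le r_p(K)$. For $p\le-2$ this is (F6).

For $-2<p<n-2$, write $k_p(|x|)=\psi(G(x))$. Then
$$\psi'(t)=\frac{t^{\frac p{n-2}-1}}{n-2}\quad(n\ge3),\qquad\psi'(t)=e^{pt}\quad(n=2).$$
Thus $\psi'>0$ and $\psi''<0$. Let $\mu$ be the $(n-2)$-equilibrium measure of $K$. Theorem 3 and (F3) give
$$W_p(K)\le\iint k_p(|x-y|)\,d\mu\,d\mu\le\iint k_p(|x-y|)\,d\sigma_R\,d\sigma_R=W_p(RB).$$
Since $k_p$ is decreasing, $r_p(K)\ge R$.

If $r_p(K)=r_q(K)$, both inequalities in this chain are equalities. Then $\mu$ is uniform on a sphere, and it is also the $p$-equilibrium measure of $K$. ∎

**Proof of Corollary 2.** The inequality is Theorem 1 with $q=n$.

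In case of equality, $K$ has the same equilibrium measure as a closed ball $B'$, whose radius must be $r_p(K)=r_n(K)$. The potential is strictly less than $W_p(K)$ outside $B'$. By (F1), $K\setminus B'$ has inner $p$-capacity zero, and hence volume zero. Since $|K|=|B'|$ and $K$ is closed, $B'\subset K$.

Conversely, a set of inner capacity zero has volume zero and is not charged by measures of finite energy. Adding it to a ball changes neither side of the inequality. ∎

Finally, consider a condenser $\mathbf A=(A_i)_{i\in I^+\cup I^-}$ in the sense of [Z]: a countable, locally finite family of closed plates in which oppositely signed plates are disjoint. For charges $a_i>0$, the quantity $1/\operatorname{cap}\mathbf A$ is the infimum of the energy of $\sum_{I^+}\mu^i-\sum_{I^-}\mu^i$, where $\mu^i\ge0$ has mass $a_i$ and is supported on $A_i$.

**Corollary 8.** *Take the kernel $|x-y|^{-p}$ with $0<p<n$. If $|A_i|=|B|R_i^n$ with $0<R_i<\infty$, then*
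$$\frac1{\operatorname{cap}\mathbf A}\le(\operatorname{Cap}_pB)^{-p}\left[\Big(\sum_{i\in I^+}a_iR_i^{-p/2}\Big)^2+\Big(\sum_{i\in I^-}a_iR_i^{-p/2}\Big)^2\right].$$
*For one plate of each sign, the bound is sharp for all charges and volumes.*

*Proof.* Assume that the right side is finite. Choose compact sets $K_i\subset A_i$ with $r_n(K_i)\ge(1-\varepsilon)R_i$, and let $\mu^i$ be $a_i$ times the equilibrium measure of $K_i$. Corollary 2 bounds the energy norm of each $\mu^i$. Apply the triangle inequality to the plates of each sign, discard the nonpositive interaction between the two signs, and let $\varepsilon\to0$. Two balls whose distance tends to infinity show sharpness. ∎
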